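\documentclass[11pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\def\be{\begin{equation}}
\def\ee{\end{equation}}
\def\e{\epsilon}
\def\F{\mathbf F}
\def\K{\mathcal K}
\def\U{\mathcal U}
\def\Z{\mathbb Z}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Isoperimetric inequalities for chains and subvarieties]{Isoperimetric inequalities for chains and complex subvarieties under K\"ahler Ricci flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Along the K\"ahler Ricci flow on a Fano manifold, we prove a uniform isoperimetric inequality for the symplectic volume of chains of every even dimension. It follows that all complex subvarieties satisfy the $L^1$ Sobolev inequality with one constant, although the curvature may blow up. For large time, this constant and the isoperimetric constant of the manifold are controlled by the dimension alone. We also give a version for every finite time singularity of the K\"ahler Ricci flow.
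\end{abstract}
\maketitle

\section{Introduction}

Let $M$ be a Fano manifold of complex dimension $m=n/2\ge2$. We consider the normalized K\"ahler Ricci flow
\be\label{krf}
\partial_t g_{i\bar j}=-R_{i\bar j}+g_{i\bar j},\qquad t\ge0,
\ee
whose K\"ahler forms $\omega=\omega(t)$ lie in $2\pi c_1(M)$.

Perelman bounded the scalar curvature and the diameter along (\ref{krf}); see \cite{ST}. Tian and Zhang \cite{TZ} proved that
\be\label{tz}
\|f\|_{n/(n-1)}\le S_0\|\nabla f\|_1+C|M|^{-1/n}\|f\|_1
\ee
for all time, with $S_0$ depending on $g(0)$ and $C$ numerical. Fang and Zheng \cite{FZ} extended this to the twisted flow. Later related results include the $L^2$ Sobolev inequalities of Guo, Phong, Song and Sturm \cite{GPSS2}, and Koirala's Gaussian isoperimetric inequality for conjugate heat kernel measures \cite{Ko}. All of these concern functions or domains on the manifold itself.

In higher codimension, the classical results are those of Federer--Fleming (see \cite{Fe}), Michael--Simon \cite{MS} and Hoffman--Spruck \cite{HS}. Li and Tian \cite{LT} treated projective varieties with the Fubini--Study metric, and \cite[Section 4.4]{McS} treats the symplectic area bounded by a short loop. These results require a fixed ambient metric, or control of its sectional curvature and injectivity radius. Along (\ref{krf}) the curvature can be unbounded \cite{LTZ}.

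Here we extend (\ref{tz}) to every even dimension, and in particular to every complex subvariety. We also remove the dependence on the initial metric and on $M$ for large time.

We use the following notation. A \emph{chain} $\Sigma$ is an integral current, for example a piecewise smooth singular chain with integer coefficients, and $|\Sigma|$ is its mass. A \emph{complex subvariety} of dimension $p$ is a holomorphic map $Z\to M$ which is an immersion on a dense open set, where $Z$ is a complex $p$-manifold, possibly noncompact. By resolution of singularities, this includes the analytic subsets of open subsets of $M$. Gradients and integrals on $Z$ refer to the metric induced by $g(t)$. We write $R$ for the Riemannian scalar curvature, $\rho$ for the Ricci form and $\mu(g,s)$ for Perelman's entropy at scale $s$. Finally $\Box=\partial_t-\Delta$ and $dd^c=2i\partial\bar\partial$, so that $\tr_\omega dd^c=\Delta$.

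\begin{theorem}\label{thm1}
There are a constant $S_0$ and a positive integer $N_0$, depending only on $m$, with the following property. For every solution of (\ref{krf}) there is a time $t_*$ such that, for $t\ge t_*$ and $1\le p\le m$:

(a) Every chain $\Sigma$ of real dimension $2p$ satisfies
\[
\dist\Big(\int_\Sigma\omega^p,\ \Big(\frac{2\pi}{N_0}\Big)^p\Z\Big)\le S_0\,|\partial\Sigma|^{\frac{2p}{2p-1}} .
\]

(b) For every complex subvariety $Z$ of dimension $p$ and every $f\in C_c^\infty(Z)$,
\[
\Big(\int_Z|f|^{\frac{2p}{2p-1}}\Big)^{\frac{2p-1}{2p}}\le S_0\int_Z\big(|\nabla f|+|f|\big).
\]

(c) Every $f\in C^\infty(M)$, with average $\bar f$, satisfies $\|f-\bar f\|_{n/(n-1)}\le S_0\|\nabla f\|_1$.

\noindent If $S_0$ is allowed to depend on $g(0)$, these statements hold for all $t\ge0$.
\end{theorem}

The method also applies to the unnormalized flow
\be\label{rf}
\partial_tg=-2Ric,\qquad\text{equivalently}\qquad\partial_t\omega=-2\rho=dd^c\log\omega^m,
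\ee
with no condition on the first Chern class or the K\"ahler class.

\begin{theorem}\label{thm2}
Let $g(t)$ be a K\"ahler solution of (\ref{rf}) on a compact manifold of complex dimension $m\ge2$, with maximal time interval $[0,T)$, $T<\infty$. There is a constant $C$, depending only on $g(0)$, such that for all $t$, all $1\le p\le m$ and all $2p$-chains $\Sigma$,
\be\label{chain}
\Big|\int_\Sigma\omega^p\Big|^{\frac{2p-1}{2p}}\le C\Big(|\partial\Sigma|+\frac{|\Sigma|}{\sqrt{T-t}}\Big).
\ee
Moreover, for all complex subvarieties $Z$ of dimension $p$ and all $f\in C_c^\infty(Z)$,
\be\label{sob}
\Big(\int_Z|f|^{\frac{2p}{2p-1}}\Big)^{\frac{2p-1}{2p}}\le C\int_Z\Big(|\nabla f|+\frac{|f|}{\sqrt{T-t}}\Big).
\ee
\end{theorem}

{\it Remark. Part (c) gives (\ref{tz}) with $C=1$. If $|\Sigma|$ is below a dimensional constant, the left side of (a) is $|\int_\Sigma\omega^p|$. The constant in (b) is independent of the degree and the singularities of $Z$.

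The time $t_*$ must depend on $g(0)$, as products of $\mathbb P^{m-1}$ with the King--Rosenau solution show. There is no uniform analogue of (c) for subvarieties, because smooth conics can degenerate to a pair of lines. The factor $(T-t)^{-1/2}$ in Theorem \ref{thm2} is optimal for every flow; see the end of Section 3.}

\medskip

Call a Ricci flow on $M\times[-2,0]$, with $M$ compact, \emph{$A$-controlled} if $|R|\le1$ and $\mu(g(t),s)\ge-A$ for all $t$ and all $0<s\le4$. This condition is preserved by parabolic rescalings that enlarge the metric. We use two known properties of such flows. Balls refer to $g(0)$.

\medskip

\noindent{\it Property A. For an $A$-controlled flow, with positive constants $c,C$ depending only on $n$ and $A$:

1. $cr^n\le|B(y,r)|\le Cr^n$ for $r\le1$.

2. $\|f\|_{2n/(n-2)}\le C(\|\nabla f\|_2+\|f\|_2)$ at time $0$.

3. For each $y$ there is a smooth $\phi:M\times[-c,0]\to[0,1]$ with $\phi(y,0)\ge c$ and $|\nabla\phi|+|\Box\phi|\le C$, which vanishes at the initial time and outside $B(y,1/2)$.}

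\medskip

\noindent{\it Property B. Let $(M_i,g_i(t))$ be $A$-controlled flows of dimension $n$ with $\sup|R_i|\to0$, and let $y_i\in M_i$. A subsequence of $(M_i,g_i(0),y_i)$ has a pointed Gromov--Hausdorff limit. The convergence is smooth on the open set $\mathcal R$ where the limit is a smooth Riemannian manifold, and volumes of balls converge. In each bounded set, the $\e$-neighborhood of the complement of $\mathcal R$ has volume $O(\e^3)$. The tangent cones of the limit are metric cones.}

\medskip

Property A1 is from \cite{P,Z2} and A2 from \cite{Z1,Ye}. For A3, multiply the function in \cite[Theorem 1.3]{BZ} by a linear function of time. Property B is due to Bamler \cite{B1,B2}; see also \cite{CW} for the Fano case. Theorem \ref{thm2} also uses two recent preprints: the Type I scalar curvature bound of Jian and Song \cite{JS1}, and the base point free theorem of Hacon and Xie \cite{HX}. Theorem \ref{thm1} uses neither.

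In Section 2 we construct, at every small scale, a holomorphic map to a projective space with controlled derivative. This is a form of the partial $C^0$ estimate, and the construction of sections follows Donaldson--Sun \cite{DS} and Tian \cite{T}. Versions along the flow appear in \cite{CW,Zk,JS2}. In Section 3 we fill the image of $\partial\Sigma$ in projective space and follow the degree of the resulting cycle from one scale to the next.

\section{Gradient bounds for holomorphic sections}

By the curvature of a Hermitian holomorphic line bundle we mean $-dd^c\log|e|^2$, where $e$ is a local holomorphic frame. It represents $4\pi c_1$. In this section we make two assumptions.

\medskip

{\it Assumption 1. $(M,g(t))$ is an $A$-controlled K\"ahler solution of (\ref{rf}).}

{\it Assumption 2. $\U\subset M$ is a weakly pseudoconvex open set, possibly $M$ itself, which carries a Hermitian holomorphic line bundle $L$ with curvature $\omega(0)$. The set $\K$ is compact and its $1$-neighborhood lies in $\U$.}

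\medskip

Constants depend only on $m$ and $A$, and the time is $0$ unless stated otherwise. Since $\partial_t^2\omega=-dd^cR$, Taylor's formula gives
\be\label{taylor}
\omega(t')=\omega(t)-2(t'-t)\rho(t)-dd^c\int_t^{t'}(t'-s)R(\cdot,s)\,ds .
\ee
This identity replaces a bound on the Ricci curvature in the next two lemmas.

\begin{lemma}\label{legrad}
Let $\lambda$ be a positive integer and $r=\lambda^{-1/2}$. If $F$ is a holomorphic section of $L^\lambda$ on $B(y,r)\subset\U$, then
\[
|F|^2(y)+\lambda^{-1}|\nabla F|^2(y)\le C\lambda^m\int_{B(y,r)}|F|^2dg .
\]
\end{lemma}

\begin{proof}
After rescaling, $\lambda=1$ and the integral equals $1$. Since $\Delta|F|^2\ge-m|F|^2$, Property A2 and Moser's iteration give $|F|\le C$ on $B(y,3/4)$.

For $t\le0$, multiply the bundle metric by $\exp\big(-mt+\int_t^0sR\,ds\big)$. By (\ref{taylor}) the new curvature is $\omega(t)+2t\rho(t)$. Let $q=e^w$ be the squared norm of $F$ in the new metric, so that $q\le C$. Off the zeros of $F$ we have $\partial_tw=-m-tR=\Delta w$.

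The function $\Xi=q|\nabla w|^2$ is a constant multiple of $|\nabla F|^2$, so it is smooth across the zeros. We have $\Box q=-\Xi$, and Bochner's formula gives
\[
\Box\Xi=-q\big(2|\nabla^2w|^2+4\nabla^2w(\nabla w,\nabla w)+|\nabla w|^4\big).
\]
Let $H$ be the $J$-invariant part of $\nabla^2w$. It is determined by $dd^cw$, so
\be\label{H}
|H|^2\le C(1+t^2|Ric|^2).
\ee
Let $P$ be the $J$-anti-invariant part of $\nabla^2w+dw\otimes dw$. Then
\[
\Box\Xi=-2q\big(|P|^2+|H|^2+2H(\nabla w,\nabla w)\big),\qquad\nabla\Xi=2q(P+H)\nabla w .
\]
The eigenvalues of $P$ come in opposite pairs, so $|Pv|^2\le\frac12|P|^2|v|^2$. Hence $|\nabla\Xi|^2/\Xi\le3q|P|^2+12q|H|^2$. Wherever $\Xi>0$ it follows that
\[
\Box\Xi\le-\frac23\frac{|\nabla\Xi|^2}{\Xi}+C|H|^2+4|H|\,\Xi .
\]

Take $\phi$ from Property A3 and put $Y=\phi^4\Xi$. Since $\frac23>\frac12$, Young's inequality gives, where $Y>0$,
\[
\Box Y+\frac{|\nabla Y|^2}{2Y}\le C\big(\phi^2\Xi+|H|^2+|H|Y\big).
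\]
As $|H|\sqrt Y\le|H|^2+\phi^2\Xi$, we deduce that
\[
\Box\sqrt{1+Y}\le C(\phi^2\Xi+|H|^2).
\]
On the other hand,
\[
\Box(\phi^2q)\le C-\tfrac12\phi^2\Xi,\qquad\Box(-t^2R)\le C-2t^2|Ric|^2 .
\]
By (\ref{H}), for a large constant $C'$ the function
\[
Q=\sqrt{1+Y}+C'(\phi^2q-t^2R)
\]
satisfies $\Box Q\le C$ where $Y>0$. Where $Y=0$, and in particular at the initial time, $Q\le C$. The maximum principle now bounds $Q$, and hence $\Xi(y,0)$.
\end{proof}

\begin{lemma}\label{ledbar}
Let $\lambda\ge2$ be an integer and $\sigma$ a smooth compactly supported section of $L^\lambda$ on $\U$. There is a holomorphic section $F$ with
\[
\int_\U|F-\sigma|^2dg\le\frac C\lambda\int_\U|\bar\partial\sigma|^2dg .
\]
\end{lemma}

\begin{proof}
By (\ref{taylor}), $\omega(-1)=\omega+2\rho-dd^cw$ with $|w|\le1/2$. Multiply the metric of $L^\lambda$ by $e^w$. The curvature of $L^\lambda\otimes K_M^{-1}$ becomes
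\[
\lambda\omega-dd^cw+2\rho=(\lambda-1)\omega+\omega(-1)\ge\tfrac\lambda2\,\omega .
\]
Now apply H\"ormander's estimate on a weakly pseudoconvex K\"ahler manifold \cite[Chapter VIII, Section 6]{De}. The factor $e^w$ affects only the constant.
\end{proof}

For a tuple $\F=(F_0,\dots,F_d)$ of sections, write $|\F|^2=\sum|F_i|^2$ and $|\nabla\F|^2=\sum|\nabla F_i|^2$.

\begin{proposition}\label{prsec}
There are a positive integer $N$ and a constant $C_0$, depending only on $m$ and $A$, such that for every positive multiple $\lambda$ of $N$ there is a tuple $\F_\lambda$ of holomorphic sections of $L^\lambda$ with
\[
|\F_\lambda|>0,\qquad|\nabla\F_\lambda|^2\le C_0\lambda|\F_\lambda|^2\qquad\text{on }\K .
\]
\end{proposition}

\begin{proof}
We claim that there is an integer $I=I(m,A)\ge4$ such that, for each integer $k\ge I$ and each $y\in\K$, there are $1\le j\le I$ and $F\in H^0(\U,L^{jk})$ with
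\be\label{peak}
|F|(y)=1,\qquad k^m\int_\U|F|^2dg\le I .
\ee

Suppose that for each $i$ the claim with $I=i$ fails for some $M_i,g_i,L_i,y_i$ and $k_i\ge i$. Apply Property B to $(M_i,k_ig_i,y_i)$, and take a tangent cone at the base point along integer factors $a\to\infty$. If $i=i(a)\ge a^2$ grows fast enough, then $(M_i,ak_ig_i,y_i)$ converges to this cone, and Property B applies to this sequence too. We use these rescaled metrics, whose K\"ahler forms are the curvatures of $L_i'=L_i^{ak_i}$.

Let $r$ be the distance to the vertex. After passing to a subsequence, the regular part $\mathcal R$ of the cone is K\"ahler, with form $dd^c(r^2/4)$. Transplant $L'_i$ to an exhaustion of $\mathcal R$ and multiply its metric by $e^{r^2/4}$. The curvatures of the resulting Chern connections tend to zero locally smoothly. So a subsequence converges, modulo gauge, to a flat unitary line bundle $E$ on $\mathcal R$.

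Let $\e>0$ be small, to be fixed in terms of $m$ and $A$. By Property B there is $\chi\in C_c^\infty(\mathcal R)$ with $0\le\chi\le1$ and
\[
\int_{\mathcal R}\big(|\nabla\chi|^2+(1-\chi)^2\big)e^{-r^2/4}\le\e .
\]
Choose a compact smooth domain $\Omega\subset\mathcal R$ containing the support of $\chi$. The flat unitary line bundles on $\Omega$ form the compact group $\mathrm{Hom}(H_1(\Omega,\Z),U(1))$. Hence some power $E^q$, $q\ge1$, is so close to the identity that it has a unit section $e$ on $\Omega$ with $|\nabla e|^2\le\e$.

The dilation by $\sqrt q$ is an isometry from $(\mathcal R,qg)$ to $(\mathcal R,g)$. It is homotopic to the identity, so it pulls $E^q$ back to an isomorphic flat bundle. Pull back $\chi e$ by this dilation and transplant it to $M_i$. We obtain compactly supported sections $\sigma_i$ of $(L_i')^q$.

Measure these sections with the original bundle metrics and with $qak_ig_i$. Since $\bar\partial$ is the $(0,1)$ part of every Chern connection, for fixed $b\in(0,1)$ and large $a$ we have
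\[
\|\sigma_i\|_2\le C,\qquad\|\bar\partial\sigma_i\|_2\le C\sqrt\e,\qquad\|\sigma_i\|_{L^2(B(y_i,b))}\ge cb^m-C\sqrt\e .
\]
The constants are independent of $\e$, $q$ and $b$.

Lemma \ref{ledbar} gives a holomorphic $F$ with $\|F-\sigma_i\|_2\le C\sqrt\e$, and Lemma \ref{legrad} gives $|\nabla F|\le C$ on $B(y_i,1)$. Using Property A1, we find
\[
|F|(y_i)\ge\sup_{B(y_i,b)}|F|-Cb\ge c-Cb^{-m}\sqrt\e-Cb .
\]
Choose $b$, and then $\e$, so that the right side is at least $c/2$. For large $a$, a multiple of $F$ satisfies (\ref{peak}) with $I=i$ and $j=qa\le i$. This contradiction proves the claim.

Put $N=I\cdot I!$ and write $\lambda=I!\,k$, so that $k\ge I$. Let $\K'$ be the $\frac12$-neighborhood of $\K$, and give sections of $L^\lambda$ the squared norm $\lambda^m\int_{\K'}|F|^2dg$. By Lemma \ref{legrad}, the sections in (\ref{peak}) are bounded by $C$ on $\K'$. Their powers $F^{I!/j}$ therefore have norm at most $C$.

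Choose finitely many of these powers so that at each point of $\K$ one of them has length at least $1/2$. Let $\F_\lambda$ be an orthonormal basis of their span. At $y\in\K$, the number $|\F_\lambda|$ is the norm of the functional $F\mapsto F(y)$, so it is at least $c$. For a unit vector $v$, the number $|\nabla_v\F_\lambda|$ is the norm of $F\mapsto\nabla_vF(y)$, which is at most $C\sqrt\lambda$ by Lemma \ref{legrad}.
\end{proof}

\section{Proof of the Theorems}

{\it Step 1. The inequality for a controlled flow.}

\begin{proposition}\label{prmain}
Under Assumptions 1 and 2, every $2p$-chain $\Sigma$ supported in $\K$ satisfies
\[
\dist\Big(\int_\Sigma\omega(0)^p,\ \Big(\frac{4\pi}N\Big)^p\Z\Big)\le C(m,A)\,|\partial\Sigma|^{\frac{2p}{2p-1}} .
\]
\end{proposition}

\begin{proof}
Write $|\partial\Sigma|=\ell^{2p-1}$ and $\Lambda_\lambda=(4\pi/\lambda)^p\Z$. Call a tuple $\F$ of holomorphic sections of $L^\lambda$ \emph{admissible} if $|\F|>0$ and $|\nabla\F|^2\le2C_0\lambda|\F|^2$ on $\K$.

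Such a tuple defines a map $\Psi$ from a neighborhood of $\K$ to $\mathbb P^d$. Let $\omega_{FS}=dd^c\log|z|^2$, which gives a line area $4\pi$, and set
\[
\vartheta=\lambda^{-1}\Psi^*\omega_{FS},\qquad\beta=-\lambda^{-1}d^c\log|\F|^2,\qquad a(\F)=\int_\Sigma\vartheta^p .
\]
Then $\omega-\vartheta=d\beta$. On $\K$, admissibility gives $0\le\vartheta\le C\omega$ and $|\beta|\le C\lambda^{-1/2}$. By Stokes' theorem,
\be\label{stokes}
\Big|\int_\Sigma\omega^p-a(\F)\Big|=\Big|\int_{\partial\Sigma}\beta\wedge\sum_{j=0}^{p-1}\omega^j\wedge\vartheta^{p-1-j}\Big|\le C\lambda^{-1/2}\ell^{2p-1}.
\ee

Next we show that there are $\e>0$ and $C_1$, independent of $d$, such that
\be\label{lattice}
\dist(a(\F),\Lambda_\lambda)\le C_1\ell^{2p}<\tfrac13(4\pi/\lambda)^p\qquad\text{whenever }\lambda\ell^2\le\e .
\ee
Identify $\mathbb P^d$ with the rank one orthogonal projections inside the Euclidean space of Hermitian matrices. The induced K\"ahler form is $\omega_{FS}/2$. A matrix within distance $1/4$ of $\mathbb P^d$ has a simple top eigenvalue, separated from the others by at least $1/2$. The corresponding spectral projection is therefore a smooth retraction of this neighborhood onto $\mathbb P^d$, with derivative bounded by an absolute constant.

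The cycle $\Psi_\#\partial\Sigma$ has mass at most $C(\sqrt\lambda\,\ell)^{2p-1}$. By Almgren's theorem \cite{A}, an integral $k$-cycle $\Gamma$ in any Euclidean space bounds a chain of mass at most $c_k|\Gamma|^{(k+1)/k}$, where $c_k$ depends only on $k$. So a mass minimizing filling of our cycle has mass at most $C(\sqrt\lambda\,\ell)^{2p}$. By the monotonicity formula, it lies within distance $C\sqrt\lambda\,\ell$ of the cycle.

For small $\e$ we can thus retract the filling to a chain $\Sigma'$ in $\mathbb P^d$ of mass at most $C\lambda^p\ell^{2p}$. The integral of $\omega_{FS}^p$ over the cycle $\Psi_\#\Sigma-\Sigma'$ lies in $(4\pi)^p\Z$. This gives the first inequality of (\ref{lattice}). The second holds after decreasing $\e$.

If $N\ell^2>\e$, the proposition is trivial. If $\ell=0$, it follows from (\ref{stokes}) and (\ref{lattice}) with $\lambda=N$. In the remaining case let $b$ be the point of $\Lambda_N$ nearest to $a(\F_N)$. We claim that
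\be\label{ind}
|a(\F_\lambda)-b|\le C_1\ell^{2p}\qquad\text{for all }\lambda=2^jN\text{ with }\lambda\ell^2\le\e .
\ee
This holds for $\lambda=N$. Suppose it holds for $\lambda$, and that $2\lambda\ell^2\le\e$. The tuples
\[
\mathbf G_u=\big(\cos u\ \F_\lambda\otimes\F_\lambda,\ \sin u\ \F_{2\lambda}\big),\qquad0\le u\le\pi/2,
\]
are admissible tuples of sections of $L^{2\lambda}$. Since $|\F_\lambda\otimes\F_\lambda|=|\F_\lambda|^2$, the continuous function $a(\mathbf G_u)$ runs from $a(\F_\lambda)$ to $a(\F_{2\lambda})$.

By (\ref{lattice}), its values lie in a union of disjoint closed intervals of radius $C_1\ell^{2p}$ centered on $\Lambda_{2\lambda}$. It starts in the interval around $b\in\Lambda_N\subset\Lambda_{2\lambda}$, so it stays there. This proves (\ref{ind}).

The largest $\lambda$ in (\ref{ind}) satisfies $\lambda^{-1/2}\le C\ell$. For this $\lambda$, (\ref{stokes}) and (\ref{ind}) give $|\int_\Sigma\omega^p-b|\le C\ell^{2p}$.
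\end{proof}

{\it Step 2. Dimensional bounds for the Fano flow.}

\medskip

If $g$ solves (\ref{krf}), then $(1-2t)g(-\log(1-2t))$ solves (\ref{rf}) up to $T=1/2$. From now on $g(t)$ denotes the unnormalized flow and $\tau=T-t$. The normalized metric is $g(t)/2\tau$. With a constant depending on $g(0)$, the next lemma is Perelman's.

\begin{lemma}\label{leA}
There is $A=A(m)$ such that, for $t$ close enough to $T$, we have $|R|\le A/\tau$, and $\mu(g(t),s)\ge-A$ for $0<s\le4\tau$.
\end{lemma}

\begin{proof}
In this proof $C$ depends only on $m$. Dervan and Sz\'ekelyhidi \cite{DSz} showed that, for any initial metric, $\mu(g(t),\tau)$ tends to the supremum of $\mu(\cdot,1/2)$ over the K\"ahler metrics in $2\pi c_1(M)$. As observed in \cite{GPSS1}, this supremum is at least $-C$. Indeed, Birkar's lower bound for the $\alpha$-invariant \cite{Bi} yields a metric in this class with $Ric\ge c(m)>0$.

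After moving the origin of time, we may thus assume that $\mu(g(0),s)\ge-C$ for $s$ near $T$. The entropy bound follows from Perelman's inequality $\mu(g(t),s)\ge\mu(g(0),t+s)$. Since $R\ge-m/t$, it remains to bound $R$ from above.

Fix $(x,t_0)$ with $\tau_0=T-t_0$ small. Let $d\nu_s=(4\pi s)^{-m}e^{-\psi}dg$ be the conjugate heat kernel measure based there, at time $t_0-s$. Norms below refer to $\nu_s$. Recall that $\frac d{ds}\int h\,d\nu_s=-\int\Box h\,d\nu_s$.

With $S=Ric+\nabla^2\psi-g/2s$, the entropy formula \cite{P} gives $\int_0^{t_0}s\|S\|_2^2\,ds\le C$. The function $\bar R(s)=\int R\,d\nu_s$ satisfies
\[
\bar R'=-2\|Ric\|_2^2\le-\bar R^2/m .
\]
Together with $R\ge-m/t$, this gives $|\bar R|\le m/s$ for $s\le t_0/2$. We can therefore choose $s_j\in[20^{-j}t_0/4,\,20^{-j}t_0/2]$, $j\ge0$, such that at $s=s_j$,
\[
s_j\|Ric\|_2\le C,\qquad\text{and}\qquad\delta_j=s_j\|S\|_2\quad\text{satisfies}\quad\sum_j\delta_j^2\le C .
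\]

Choose $U$ with $dd^cU=\omega-2\tau\rho$ at time $0$, and let $\partial_tU=m-\tau R$. Then $dd^cU=\omega-2\tau\rho$ at all times, and $\Box U=0$. If also $\Box V=0$, the one form $\beta=d^cU-dV$ satisfies $(\partial_t-\Delta)\beta=-Ric(\beta)$, because $J$ is parallel and commutes with $Ric$. Hence
\be\label{beta}
\Box|\beta|^2=-2|\nabla\beta|^2,\qquad\Box|\beta|\le0 .
\ee
Put $D_j=s_j^{-1/2}\inf_V\|d^cU-dV\|_4$ at $s=s_j$, where $V$ ranges over $C^\infty(M)$. By (\ref{beta}), $D_0$ is bounded independently of $(x,t_0)$.

Suppose $s_j\ge\tau_0$, and rescale so that $s_j=1$. Let $\beta=d^cU-dV$ have least $L^2$ norm. Then $\|\beta\|_2\le D_j$, $\|d\beta\|_2\le C$, and $\beta$ is coclosed with respect to $\nu$. For every one form $\gamma$, the weighted Weitzenb\"ock formula gives
\[
\int\langle d\beta,d\gamma\rangle\,d\nu=\int\Big(\langle\nabla\beta,\nabla\gamma\rangle+\tfrac12\langle\beta,\gamma\rangle+S(\beta,\gamma)\Big)d\nu .
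\]
Take $\gamma=\beta/\sqrt{1+|\beta|^2}$. Then $|\gamma|\le1$, $\langle\beta,\gamma\rangle\ge|\beta|-1$, and $\langle\nabla\beta,\nabla\gamma\rangle\ge|\nabla\gamma|^2\ge\frac12|d\gamma|^2$. It follows that
\[
\|\beta\|_1\le1+\|d\beta\|_2^2+2\|S\|_2\|\beta\|_2\le C+2\delta_jD_j .
\]

Extend $V$ by the heat equation. By hypercontractivity \cite[Theorem 12.1]{B3}, the $L^4(\nu_{s'})$ norm of a nonnegative subsolution is at most its $L^{4/3}(\nu_s)$ norm when $s'\le s/9$. Since $s_{j+1}\in[1/40,1/10]$, we obtain
\[
D_{j+1}\le C\|\beta\|_1^{1/2}\|\beta\|_2^{1/2}\le C+\big(\tfrac14+C\sqrt{\delta_j}\big)D_j .
\]
The coefficient of $D_j$ is always at most $C$, and it exceeds $1/2$ for at most $C$ indices. Thus $D_j\le C(1+2^{-j}D_0)$ as long as $s_j\ge\tau_0$.

Take the last such $j$, so that $s_j\le40\tau_0$. If $t_0$ is close enough to $T$, independently of $x$, then $D_j\le C$. Choose a nearly optimal $V$ and extend it by the heat equation. Then (\ref{beta}) gives $\int_0^{s_j}\|\nabla\beta\|_2^2\,ds\le C\tau_0$. As $d\beta=\omega-2\tau\rho$ and $\tau\ge\tau_0$, we conclude that
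\[
R(x,t_0)=\bar R(s_j)+2\int_0^{s_j}\|Ric\|_2^2\,ds\le C/\tau_0 .\qedhere
\]
\end{proof}

{\it Step 3. Proof of Theorem \ref{thm1}.}

\medskip

Fix an integer $k=k(m)\ge\max(A,1)$. For $t$ close to $T$, Lemma \ref{leA} shows that
\be\label{rescale}
\tilde g(t')=\frac k\tau\,g\Big(t+\frac{\tau t'}k\Big),\qquad-2\le t'\le0,
\ee
is $A$-controlled. The form $\tilde\omega(0)$ represents $4\pi c_1(K_M^{-k})$. So Assumption 2 holds with $\K=\U=M$ and $L=K_M^{-k}$. Since $\tilde g(0)$ is $2k$ times the normalized metric, Proposition \ref{prmain} gives (a) with $N_0=kN$.

In the normalized metric, (a) implies
\be\label{weak}
\Big|\int_\Sigma\omega^p\Big|^{\frac{2p-1}{2p}}\le C(|\partial\Sigma|+|\Sigma|).
\ee
Indeed, $|\int_\Sigma\omega^p|\le p!\,|\Sigma|$. If $|\Sigma|$ is small, the nearest lattice point is therefore $0$. Otherwise (\ref{weak}) is trivial.

Now let $Z$ and $f$ be as in (b), and let $Z_u=\{|f|>u\}$ for a regular value $u>0$. Since $\omega^p/p!$ is the volume form of $Z$, applying (\ref{weak}) to the image of $Z_u$ gives
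\[
|Z_u|^{\frac{2p-1}{2p}}\le C(|\partial Z_u|+|Z_u|).
\]
By Minkowski's inequality and the coarea formula,
\[
\|f\|_{\frac{2p}{2p-1}}\le\int_0^\infty|Z_u|^{\frac{2p-1}{2p}}du\le C\int_Z(|\nabla f|+|f|).
\]
The set where $Z\to M$ is not an immersion has real codimension at least two and contributes to none of these terms. This proves (b).

For (c) we adapt Ledoux's heat equation argument \cite{Le}, working in the unnormalized flow. By \cite{KMM}, $|M|\le C(m)\tau^m$. With Property A1 this bounds the diameter by $C\sqrt\tau$. Under the bounds of Lemma \ref{leA}, \cite[Theorem 1.4]{BZ} shows that the heat kernel from time $t$ to $t_1=t+\tau/2$ is at least $c\tau^{-m}e^{-Cd_t^2/\tau}$. It is therefore at least $c\tau^{-m}$.

Let $h$ solve the heat equation on $[t,t_1]$ with $0\le h\le1$. The maximum principle, applied to $2(t'-t)|\nabla h|^2+h^2$, gives $|\nabla h|\le(t'-t)^{-1/2}$ at time $t'$. Thus
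\[
\Box|\nabla h|\le0,\qquad\Box\big(h(1-h)\big)\le2(t'-t)^{-1/2}|\nabla h| .
\]
Integrate both inequalities using $|R|\le C/\tau$, and let the initial value approximate the indicator function of a smooth domain $D$. We find
\[
c\tau^{-m}|D|\,|M\setminus D|\le\int_Mh(1-h)\,dg(t_1)\le C\sqrt\tau\,|\partial D| .
\]
So the Cheeger constant of the normalized metric is at least $c(m)$. Equivalently, $\|f-\bar f\|_1\le C\|\nabla f\|_1$. Together with (b) for $Z=M$, this gives (c).

Finally, on $[0,t_*]$ the metrics are uniformly equivalent to $g(0)$. By the Federer--Fleming inequality for $g(0)$ \cite[Section 4.4]{Fe}, a boundary $\partial\Sigma$ of small mass has a filling of mass at most $C|\partial\Sigma|^{2p/(2p-1)}$. Since the periods of $\omega^p$ lie in $(2\pi)^p\Z$, this gives (a), and hence (b), with a constant depending on $g(0)$. Part (c) is standard on this interval. \qed

\medskip

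{\it Step 4. Proof of Theorem \ref{thm2}.}

\medskip

Constants now depend on $g(0)$. Inequality (\ref{sob}) follows from (\ref{chain}) as in Step 3. On compact time intervals, (\ref{chain}) follows from the Federer--Fleming inequality, since cycles of small mass are boundaries. So let $t$ be close to $T$.

Jian and Song \cite{JS1} proved that $|R|\le C/\tau$. With Perelman's monotonicity, this shows that (\ref{rescale}) is $A$-controlled for fixed $A$ and $k$.

By Hacon and Xie \cite{HX}, there are a holomorphic map $\Phi:M\to X$ with connected fibers onto a compact normal K\"ahler space, and a K\"ahler form $\theta_X$, such that $\theta=\Phi^*\theta_X$ represents $\lim_{t\to T}[\omega(t)]$. If $X$ is a point, Theorem \ref{thm1} applies. Otherwise write
\[
\omega-2\tau\rho=\theta+dd^cu,\qquad\partial_tu=m-\tau R .
\]
We recall the usual Schwarz lemma argument (cf.\ \cite{SW}). Since $\partial_tu\le C$ and $\Box u=\tr_\omega\theta\ge0$, the function $u$ is bounded. Computing in finitely many local embeddings of $X$ gives $\Box\log\tr_\omega\theta\le C'\tr_\omega\theta$. The maximum principle for $\log\tr_\omega\theta-(C'+1)u$ then gives $\theta\le C\omega$.

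Cover $X$ by finitely many open sets $W$, each a closed analytic subset of a ball, on which $\theta_X=dd^c\varphi$. Each $\U=\Phi^{-1}(W)$ is weakly pseudoconvex. On $\U$, the metric $e^{-(u+\varphi\circ\Phi)/\tau}\omega^m$ on $K_M^{-1}$ has curvature $\omega/\tau$. Hence $K_M^{-k}$ has curvature $\tilde\omega(0)$. Since $\theta\le C\omega$, for small $\tau$ every $\tilde g(0)$-ball of radius $3$ lies in some $\U$. So Assumption 2 holds with $\K$ any closed unit ball.

It remains to prove (\ref{weak}) for $\tilde g(0)$, and we may assume that $|\Sigma|$ is small. Take a maximal $\frac18$-separated set $\{x_i\}$. By Property A1, the balls $B(x_i,1/4)$ have bounded overlap. Slicing successively along spheres about the $x_i$, with suitable radii in $(1/8,1/4)$, we write $\Sigma=\sum\Sigma_i$. Here $\Sigma_i$ is supported in $B(x_i,1/4)$ and
\[
|\Sigma_i|\le|\Sigma|,\qquad\sum_i|\partial\Sigma_i|\le|\partial\Sigma|+C|\Sigma| .
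\]
For each $\Sigma_i$ the nearest lattice point in Proposition \ref{prmain} is $0$. Therefore
\[
\Big|\int_\Sigma\tilde\omega(0)^p\Big|\le C\sum_i|\partial\Sigma_i|^{\frac{2p}{2p-1}}\le C\big(|\partial\Sigma|+|\Sigma|\big)^{\frac{2p}{2p-1}} .
\]
Scaling back gives (\ref{chain}). \qed

\medskip

We close with three remarks. First, the limiting class in Step 4 is not K\"ahler, so some fiber of $\Phi$ has a component $Z$ of dimension $p\ge1$. Its volume is a constant times $(T-t)^p$. Taking $f=1$ shows that the factor $(T-t)^{-1/2}$ in (\ref{sob}) cannot be replaced by one of smaller order.

Second, let $Z$ be compact and connected in Theorem \ref{thm1}, and let $t\ge t_*$. By (b), the volume $V(r)$ of an intrinsic ball of $Z$ satisfies $V^{(2p-1)/2p}\le S_0(V'+V)$ for almost every $r$. Hence $V(r)\ge c(m)r^{2p}$ for $r\le1$. Counting disjoint unit balls shows that the intrinsic diameter of $Z$ is at most $C(m)\int_Zc_1(M)^p$.

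Third, Assumptions 1 and 2 do not imply the analogue of (b) for real minimal submanifolds. Consider the Ricci flat metrics in the hyperplane class on smooth quartic surfaces degenerating to a nodal one. Their diameters are bounded \cite{RZ}, so as static flows they satisfy both assumptions uniformly. After a hyperk\"ahler rotation, the vanishing class is represented by a holomorphic curve whose area tends to zero. These curves are minimal surfaces for the original metrics. The rotated structures also show that Assumption 2 cannot be dropped from the proof of (b). We do not decide which Fano flows satisfy a uniform Michael--Simon inequality for all real submanifolds.

\end{document}
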